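\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fb}{\bar{\mathbb F}_p}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\GL}{\operatorname{GL}}

\begin{document}

\title[Jacobians isogenous to a power of an elliptic curve]{Bad Reduction and Jacobians Isogenous to a Power of an Elliptic Curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study curves of arbitrary genus whose Jacobians are isogenous to a power of an elliptic curve $E$. We prove that for almost all $E$ over $\Q$, no power $E^g$ with $g\ge 12$ is isogenous to a Jacobian over $\C$. More precisely, every curve whose Jacobian is isogenous to a power of such an $E$ deforms together with $E$. We also obtain an absolute genus bound for non-isotrivial $E$ in all sufficiently large characteristics. The proofs compare the stable reductions of the curve at several places and use a non-archimedean analogue of the Castelnuovo--Severi inequality.
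\end{abstract}

\maketitle

\section{Introduction}

Ekedahl and Serre \cite{ES} asked whether the genus of a complex curve is bounded when its Jacobian is isogenous to a product of elliptic curves. (Curves are smooth, projective and connected.) The question is open, and the largest known example has genus $1777$, see \cite{Au}. Over a fixed finite field the genus is bounded \cite{Se}, \cite{EHR}. For curves over a fixed number field there are bounds under additional hypotheses \cite{CLZ}. These arguments need control of the field of definition, which is lost as soon as arbitrary isogenies are allowed.

Our starting point is the work of Bruinier, Yang and Yu \cite{BYY}. They show that a genus two curve whose Jacobian is a product of isogenous CM elliptic curves has strongly constrained stable reduction. Here we use stable reduction to bound the genus of a curve $X$ with $J(X)$ isogenous to $E^g$. For transcendental $j(E)$ one has $g\le 11$, by work of Lu and Zuo \cite{LZ} as extended by de Gaay Fortman and Schreieder \cite[Appendix B]{GS}. That proof lets $X$ move in a family, and so it does not apply to algebraic $j(E)$. We show that a typical elliptic curve over $\Q$ nevertheless behaves like a transcendental one. We order the curves $y^2=x^3+Ax+B$ with $A,B\in\Z$ by $\max(|A|^3,B^2)$.

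\begin{theorem}\label{thm:main}
For all $E/\Q$ outside a set of density zero, the following holds. If $X$ is a complex curve of genus $g$ whose Jacobian is isogenous to $E^g$, then $g\le 11$. Moreover, $X$ is a member of a family of curves whose Jacobians are isogenous to the $g$-th power of a varying elliptic curve.
\end{theorem}

There is no condition on the field of definition of $X$, on the degree of the isogeny, or on polarizations. In particular, such an $E$ has rank less than $g$, modulo constants, over the function field of every complex curve of genus $g\ge12$.

We treat large and small genera by different methods. For $E$ over a number field $k$, let $\iota(E)$ be the index in $\GL_2(\hat\Z)$ of the image of $\operatorname{Gal}(\bar k/k)$ acting on the torsion of $E$.

\begin{theorem}\label{thm:uniform}
For every $\iota$ there are effective constants $s(\iota)$ and $g_0(\iota)$ with the following property. Let $E$ be an elliptic curve over a number field with $\iota(E)\le\iota$. Assume that $j(E)$ is non-integral at places above at least $s(\iota)$ rational primes. Then $E^g$ is not isogenous over $\C$ to a Jacobian for any $g>g_0(\iota)$.
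\end{theorem}

The proof uses neither Hodge theory nor the Miyaoka--Yau inequality. It therefore also gives a case of the Coleman--Oort problem in positive characteristic, with a bound independent of the characteristic. For the complex problem in large genus see \cite{CO}.

\begin{theorem}\label{thm:charp}
There are absolute constants $p_1$ and $g_1$ with the following property. Let $E$ be an elliptic curve over an algebraically closed field of characteristic $p>p_1$ with $j(E)\notin\Fb$. Then $E^g$ is not isogenous to a Jacobian for any $g>g_1$.
\end{theorem}

We now outline the arguments. At a place where $j(E)$ has a pole, $X$ is a Mumford curve. Let $G$ be the dual graph of its stable reduction. The period attached to two disjoint cycles of $G$ is a root of unity congruent to $1$, so its order is a power of the residue characteristic. This order can also be read off at a place of different residue characteristic, and we deduce that the period usually equals $1$. The theta function of a short cycle is then a single-valued function of small degree on the rest of the curve.

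One such function forces $G$ to contain many cycles of bounded length (Proposition~\ref{prop:many}). On the other hand, a Mumford curve can carry only boundedly many of the resulting functions (Theorem~\ref{thm:CS}). This proves Theorems~\ref{thm:uniform} and~\ref{thm:charp}. For each of the finitely many remaining genera, we use equidistribution of special curves to show that $X$ deforms with $E$ (Proposition~\ref{prop:deform}).

Several ingredients have antecedents. Large Galois orbits in an isogeny class were used to exclude Jacobians of a fixed genus by Masser and Zannier \cite{MZ}. Lemma~\ref{lem:mann} is a variant of Mann's theorem \cite{Ma}. Lemma~\ref{lem:cut} follows the principle that gonality bounds treewidth \cite{DG}.

\begin{remark}
We do not settle the question of Ekedahl and Serre. The method needs places of multiplicative reduction, so it does not apply to the CM curves of \cite{BYY}. Nor does it cover products of non-isogenous elliptic curves. We do not claim that $11$ is optimal. By the second assertion of Theorem~\ref{thm:main}, any improvement for transcendental $j$ carries over.
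\end{remark}

In Section~\ref{sect:mumford} we recall Mumford curves and compare their periods at different places. In Section~\ref{sect:valence} we bound the valence of $G$, and in Section~\ref{sect:cycles} we produce short cycles. Section~\ref{sect:CS} contains the main analytic result. The theorems above are proved in Section~\ref{sect:proofs}.

\section{Mumford curves and their periods}\label{sect:mumford}

\subsection{Graphs}
Graphs are finite and may have loops and multiple edges. The \emph{genus} of $G$ is the rank of the group $H_1(G)$ of integral flows. We write $c_e$ for the value of a flow $c$ on an oriented edge $e$. A \emph{cycle} is an embedded circle, which we also view as a flow. Its \emph{length} is its number of edges, and its \emph{size} is the sum of the valences of its vertices. \emph{Disjoint} means without common vertices.

Two edges $e,e'$ that are not bridges are in the same \emph{class} if the functionals $c\mapsto c_e$ and $c\mapsto c_{e'}$ agree up to sign. Every cycle is a union of classes. If the edges have metric lengths $\ell_e$, we give $H_1(G)$ the quadratic form $\sum\ell_ec_e^2$.

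\begin{lemma}\label{lem:graph}
\begin{enumerate}
\item An isomorphism $H_1(G)\cong H_1(G')$ that preserves the quadratic forms up to a scalar matches the non-zero edge functionals up to sign. Hence it matches classes and cycles, and it preserves edge-disjointness of cycles.
\item Let $\Gamma$ be a graph without isolated vertices whose edges are partitioned into non-empty sets $C_1,\dots,C_d$ with $d\ge3$. Assume that $H_1(\Gamma)\cong\{x\in\Z^d:\sum x_i=0\}$ with $c_e=\pm x_i$ for $e\in C_i$. Then the $C_i$ are paths with the same two endpoints and no other common points.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Delaunay decomposition of the quadratic form is cut out by the hyperplanes $c_e\in\Z$, see \cite{OS} and \cite[Section 3]{CV}. So it determines the functionals. The cycles are the non-zero flows of minimal support with values in $\{0,\pm1\}$.

(2) The union of any three of the $C_i$ has genus two, no bridges, and three cycles. So it consists of three paths with common endpoints, and these paths are the three sets. Now let the triple vary.
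\end{proof}

\subsection{Periods}
Let $K$ be $\C_p$ or the completed algebraic closure of $\Fb((T))$. Let $v$ be its valuation and $\fm$ its maximal ideal. Let $X/K$ be a Mumford curve of genus $g\ge2$. We view the dual graph $G$ of its stable reduction as the skeleton of the Berkovich space of $X$. All valences are at least $3$, so $G$ has fewer than $2g$ vertices and fewer than $3g$ edges.

By \cite{MD} (see also \cite{GP}), each $a\in H_1(G)$ defines a multivalued analytic unit $u_a$ on $X$. The function $v(u_a)$ has slope $a_e$ on the edge $e$ and is locally constant off $G$. Continuation along $b\in H_1(G)$ multiplies $u_a$ by a constant $q(a,b)$. The pairing $q$ is symmetric and bimultiplicative, and
\[
v(q(a,b))=\sum_e\ell_ea_eb_e,\qquad J(X)(K)=\Hom(H_1(G),K^\times)/H_1(G).
\]

Each vertex corresponds to a projective line over $\Fb$, with a point $x_h\neq\infty$ for each half-edge $h$ at that vertex. Let $a_h$ be the outflow of $a$ along $h$. On this line $u_a$ reduces to a multiple of $\prod_h(z-x_h)^{a_h}$. Its reduction is constant along edges with $a_e=0$. Hence, if $a$ and $b$ have no common edge, then
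\begin{equation}\label{eq:cross}
q(a,b)\equiv\prod_{\text{vertices}}\ \prod_{h\ne h'}(x_h-x_{h'})^{a_hb_{h'}}\pmod\fm .
\end{equation}
In particular, $q(a,b)\in1+\fm$ if $a$ and $b$ have disjoint supports.

\subsection{Comparison of places}
Let $E$ be an elliptic curve over a number field $k$, with adelic Tate module $T$. Let $X$ be a curve of genus $g\ge2$ with $J=J(X)$ isogenous to $E^g$. By Torelli's theorem $X$ is defined over $\bar k$.

An embedding $\fp:\bar k\to\C_p$ with $|\fp(j(E))|>1$ makes $E$ a Tate curve $\C_p^\times/q_E^\Z$. The roots of unity then define a rank one summand of $T$, which we call the \emph{line} of $\fp$. The curve $X$ becomes a Mumford curve, with graph $G_\fp$ and periods $q_\fp$.

\begin{proposition}\label{prop:compare}
Fix the line $\Lambda$ of some embedding. There are a lattice $H$, a symmetric bilinear form $S:H\times H\to\Q$, and elements $\theta(a,b)\in\Q/\Z$ defined whenever $S(a,b)=0$, with the following properties for every $\fp$ with line $\Lambda$.
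\begin{enumerate}
\item There is an identification $H=H_1(G_\fp)$ under which $v(q_\fp)=v(q_E)S$.
\item There is an isomorphism $\psi_\fp$ from $\Q/\Z$ to the roots of unity of $\C_p$ such that $q_\fp(a,b)=\psi_\fp(\theta(a,b))$ whenever $S(a,b)=0$.
\item If $\sigma\in\operatorname{Gal}(\bar k/k)$ acts by $t\in\hat\Z^\times$ on $\Lambda$ and by $t^{-1}$ on $T/\Lambda$, then $\psi_{\fp\sigma}=\psi_\fp^{t^2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $P$ be the adelic Tate module of $J$, and put $A=\Hom(J,E)\otimes\Q$. For $b\in A$ let $b^\dagger\in\Hom(E,J)\otimes\Q$ be its dual. Define
\[
S(a,b)=a\circ b^\dagger\in\Q,\qquad V_0=\sum_{b\in A}b^\dagger(\Lambda\otimes\Q),\qquad H=\{a\in A: a(P\cap V_0)\subset\Lambda\}.
\]
These objects depend only on $\Lambda$.

Now choose $\fp$. Homomorphisms between $J$ and $E$ lift to the uniformizing tori. So $P\cap V_0$ is the Tate module of the torus of $J$. Lifting gives an injection $A\to H_1(G_\fp)\otimes\Q$, which is bijective for dimension reasons. It identifies $H$ with the character group $H_1(G_\fp)$. By duality, $b^\dagger$ sends the period $q_E$ of $E$ to the period $b$ of $J$. Thus $q_\fp(a,b)$ equals $q_E^{S(a,b)}$ up to a root of unity, which proves (1).

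Fix a basis $e,f$ of $T$ with $\Lambda=\hat\Z e$. The uniformizations identify $P/(P\cap V_0)$ with $H\otimes\hat\Z$, and $T/\Lambda$ with $\hat\Z$. So for $b\in H$ there is $\tilde b\in P$ with $\tilde b\equiv b^\dagger f\pmod{V_0}$. If $a\in H$ and $S(a,b)=0$, then $a(\tilde b)$ lies in $\Lambda\otimes\Q$ and is well defined modulo $\Lambda$. We write it as $\theta(a,b)e$. This definition does not involve $\fp$.

Suppose that $e$ and $f$ are given at $\fp$ by compatible systems of roots of $1$ and of $q_E$. Then $\tilde b$ is a system of roots of the period $b$, and $a(\tilde b)$ is a system of roots of $q_\fp(a,b)$. This gives (2). In general $f$ differs from such a system by a unit of $\hat\Z$ and an element of $\Lambda$, which only changes $\psi_\fp$ by that unit. Replacing $\fp$ by $\fp\sigma$ rescales the images of $e$ and $f$ by $t$ and $t^{-1}$, which gives (3).
\end{proof}

We say that a Mumford curve has \emph{type $\iota$} if two conditions hold.
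\begin{enumerate}
\item[(a)] The period $q(a,b)$ is a root of unity whenever it has valuation $0$.
\item[(b)] There is a subgroup $U\subset\hat\Z^\times$ of index at most $\iota$ with the following property. For each $t\in U$ there are a Mumford curve $X_t/K$, with graph $G_t$ and periods $q_t$, and an isometry $H_1(G)\cong H_1(G_t)$ such that $q_t(a,b)=q(a,b)^{t^2}$ whenever $v(q(a,b))=0$.
\end{enumerate}
In Proposition~\ref{prop:compare}, intersect the Galois image with the group of matrices $\operatorname{diag}(t,t^{-1})$. We see that $X$ has type $\iota(E)$ at every $\fp$.

\section{Bounding the valence}\label{sect:valence}

All constants in this section are independent of $p$.

\begin{lemma}\label{lem:mann}
Given $s$ and $\iota$, there is $N\ge1$ with the following property. Let $U\subset\hat\Z^\times$ have index at most $\iota$. Let $c_i,\zeta_i\in\Fb^\times$ satisfy $\sum_{i=1}^sc_i\zeta_i^{t^2}=0$ for all $t\in U$. Then $(\zeta_i/\zeta_j)^N=1$ for some $i\ne j$.
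\end{lemma}

\begin{proof}
By van der Waerden's theorem, choose $W$ such that every $\iota$-colouring of $W$ consecutive integers has a monochromatic $s$-term progression. Choose $W'\geq 2$ in the same way for two colours and $W$ terms. Put $D=8\cdot W'!$.

There is $u\in\hat\Z^\times$ such that $1+jDu$ is a square in $\hat\Z^\times$ for $0\le j<W$. Indeed, at a prime $l\le W'$ take $u=1$. At a prime $l>W'$ choose a $W$-term progression $x+jy$ in $[1,W']$ with constant Legendre symbol, and take $Du=y/x$.

Colour $j$ by the class of $1+jDu$ in $(\hat\Z^\times)^2/U^2$, and divide a monochromatic progression by its first term. We obtain $d$, equal to a unit times a divisor of $N=D\cdot W!$, with $1+jd\in U^2$ for $0\le j<s$. Thus $\sum_ic_i\zeta_i(\zeta_i^d)^j=0$ for these $j$. By Vandermonde's determinant, two of the $\zeta_i^d$ coincide.
\end{proof}

\begin{lemma}\label{lem:ramsey}
Given $\iota$, there is $n$ with the following property. Let $U$ be as above and let $(\zeta_{ij})$ be an $n\times n$ matrix over $\Fb^\times$. Suppose that a non-zero polynomial of degree at most $20$ vanishes on all $5\times5$ submatrices of $(\zeta_{ij}^{t^2})$, for all $t\in U$. Then $(\zeta_{ij})$ has a $9\times9$ submatrix of rank one.
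\end{lemma}

\begin{proof}
Take rows $i_1<\dots<i_5$ and columns $j_1<\dots<j_5$. Lemma~\ref{lem:mann}, applied to the monomials of the polynomial, gives a relation $\prod\zeta_{i_\alpha j_\beta}^{n_{\alpha\beta}}=1$ with bounded exponents, not all zero. By the product Ramsey theorem we may pass to a large submatrix on which the exponents do not depend on the chosen rows and columns.

Pick $\alpha,\beta$ with $r=n_{\alpha\beta}\ne0$. Fix the other eight indices so that $i_\alpha$ and $j_\beta$ can range over long intervals. On these intervals $\zeta_{ij}^r=(A_iB_j)^r$ for suitable $A_i,B_j$. By Ramsey's theorem again, the $r$-th root of unity $\zeta_{ij}/(A_iB_j)$ is constant on a $9\times9$ submatrix.
\end{proof}

\begin{proposition}\label{prop:valence}
There is $V=V(\iota)$ such that, for a Mumford curve of type $\iota$, each vertex of $G$ has at most $V$ half-edges that do not belong to bridges.
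\end{proposition}

\begin{proof}
Let $n$ be as in Lemma~\ref{lem:ramsey}, and suppose that the vertex $o$ has very many such half-edges. We claim that $G$ contains one of the following:
\begin{enumerate}
\item[(i)] $2n$ cycles, any two of which meet exactly in $o$;
\item[(ii)] $2n+2$ paths from $o$ to a vertex $o'$ with no other common points.
\end{enumerate}
If many components of $G\setminus\{o\}$ have at least two ends at $o$, we get (i). Otherwise one component has many ends, and we join them by a tree inside it. If this tree has a vertex of large valence, we get (ii). If not, it contains many disjoint paths between leaves, and we get (i). Below, bars denote reduction modulo $\fm$.

\emph{Case (i).} Let the cycle $a_i$ leave $o$ at $x_i$ and return at $y_i$. By \eqref{eq:cross},
\[
\zeta_{ij}:=\bar q(a_i,a_j)=\frac{(x_i-x_j)(y_i-y_j)}{(x_i-y_j)(y_i-x_j)}\ne1,\qquad
\frac1{1-\zeta_{ij}}=-\frac{(x_i-y_j)(y_i-x_j)}{(x_i-y_i)(x_j-y_j)}.
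\]
Use $n$ of the cycles as rows and the others as columns. Then the matrix $(1/(1-\zeta_{ij}))$ has rank at most $4$.

In $G_t$ the $a_i$ are edge-disjoint cycles whose union contains no further cycle. They meet pairwise, because $\bar q_t(a_i,a_j)\ne1$. So they pass through one common vertex and meet nowhere else. Hence the rank bound also holds for $(\zeta_{ij}^{t^2})$.

After clearing denominators, Lemma~\ref{lem:ramsey} gives a $9\times9$ submatrix with $\zeta_{ij}=A_iB_j$. By Cauchy's determinant, either the $A_i$ or the $B_j$ take at most four values. By symmetry we may assume that three of the $B_j$ are equal. For each row $i$ there is then a M\"obius transformation $\gamma_i$ which fixes $x_i,y_i$ and sends $x_j$ to $y_j$ for these three $j$. All $\gamma_i$ coincide. So this transformation has more than two fixed points, although it is not the identity. This is a contradiction.

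\emph{Case (ii).} Let the path $P_i$ be attached at $x_i$ and $y_i$ on the lines of $o$ and $o'$. Put $M_{ij}=(x_i-x_j)(y_i-y_j)$. Reserve two paths $P_0,P_\infty$, and divide the others into $n$ rows and $n$ columns. By \eqref{eq:cross},
\[
\zeta_{ij}:=\bar q(P_i-P_0,P_j-P_\infty)=\frac{M_{ij}M_{0\infty}}{M_{i\infty}M_{0j}}.
\]
This matrix has rank at most $4$. By Lemma~\ref{lem:graph} the same configuration of paths occurs in $G_t$, so $(\zeta_{ij}^{t^2})$ also has rank at most $4$.

By Lemma~\ref{lem:ramsey}, $(M_{ij})$ has rank one on three rows, say $1,2,3$, and three columns. The equation $(x_1-x)(y_1-y)=c(x_2-x)(y_2-y)$ with $c\ne0$ is the graph of a M\"obius transformation sending $x_1$ to $y_2$. So the transformation that sends $x_j$ to $y_j$ for the three columns sends $x_1$ to $y_2$. For the same reason it sends $x_1$ to $y_3$, a contradiction.
\end{proof}

\section{Functions of small degree and short cycles}\label{sect:cycles}

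We use standard facts about a finite morphism of smooth Berkovich curves \cite{BPR}, \cite{ABBR}. Paths lift. The morphism is piecewise linear and multiplies lengths by the local degree. The local degrees in a fibre add up to the degree. We also use the slope formula: for an analytic function $f\neq 0$, the outgoing slopes of $v(f)$ add up to zero at each interior point that is not a zero of $f$.

\subsection{Pure cycles}
We call a cycle $a$ \emph{pure} if $q(a,c)=1$ for every cycle $c$ disjoint from $a$.

\begin{lemma}\label{lem:function}
Let $a$ be pure, and let $\Omega$ be a component of $G\setminus a$ with $d$ ends. Let $X_\Omega$ be its preimage under the retraction $X\to G$. Then a branch of $u_a$ on $X_\Omega$ is a constant multiple of $1+y$, where $y$ is a finite morphism of degree $d$ from $X_\Omega$ to the open unit disc.
\end{lemma}

\begin{proof}
By purity $u_a$ is single-valued on $X_\Omega$. Its valuation and reduction are constant there, so we may normalize it to $1+y$ with $|y|<1$. At a vertex of $a$ the reduction of $u_a$ has degree one. Hence $v(y)$ tends to $0$ with slope of absolute value one at each end. So $y$ is proper of degree $d$.
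\end{proof}

\begin{lemma}\label{lem:cut}
Let $V$ be as in Proposition~\ref{prop:valence}, and suppose that $G$ has a pure cycle of length $\lambda$. After deleting the bridges and at most $V\lambda+g/16$ other edges, every component of $G$ has at most $32V^3\lambda$ edges.
\end{lemma}

\begin{proof}
Delete the bridges and all edges meeting the cycle. Put $s=32V^2\lambda$. Let $\Omega$ be as in Lemma~\ref{lem:function}, with $n_\Omega$ vertices. Then $d\le V\lambda$.

The disc is a rooted tree, and we mark in it the images under $y$ of these vertices, with multiplicity. Repeatedly remove a lowest point that has more than $s$ remaining marks at or below it. After removing at most $n_\Omega/s$ points, each component carries at most $s$ marks. Each removed point has at most $V\lambda$ preimages in $\Omega$, and we delete the edges containing them. Over all $\Omega$ this costs at most $V^2\lambda\cdot2g/s=g/16$ edges. Each remaining component has at most $s$ vertices.
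\end{proof}

\subsection{Regular vertices}
Let $\nu(G)$ be the largest number of edge-disjoint cycles in $G$. We call a vertex $o$ \emph{regular} if it has valence $3$, or if it lies in a single block $B$ and $B-o$ is $2$-connected with at least three vertices.

\begin{lemma}\label{lem:regular}
If $G$ is connected with all valences at least $3$, then at most $24\nu(G)$ vertices are not regular.
\end{lemma}

\begin{proof}
Decompose $G$ into blocks, and the blocks into split components \cite{HT}. This gives a tree of \emph{pieces} with the following properties.
\begin{itemize}
\item Each piece is a loop, a bridge, two or three parallel edges, a triangle, or a simple $3$-connected graph.
\item Each edge of $G$ lies in exactly one piece. A piece has at most one further (virtual) edge for each neighbour, and only pieces with at least three edges have virtual edges.
\item The pieces containing a given vertex form a subtree. Adjacent pieces share at most two vertices, and at most one if they belong to different blocks.
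\end{itemize}
A vertex lying in a single piece is regular.

A non-empty forest without isolated vertices, in which all but $\beta$ vertices have valence at least $3$, has at most $2\beta-3$ edges. It follows that the edges of $G$ in a leaf piece contain a cycle. The same holds for six consecutive pieces that have two neighbours each, because they contain at least six edges of $G$ and $\beta\le4$.

Suppose there is more than one piece. Let $l$ be the number of leaves, and $h$ the largest number of disjoint runs of six such pieces. Then $l+h\le\nu(G)$. At most $l$ pieces have more than two neighbours, and those with two neighbours form at most $2l$ chains. So there are at most $2l+6h+10l\le12\nu(G)$ pieces. Hence at most $24\nu(G)$ vertices lie in more than one piece.
\end{proof}

\begin{lemma}\label{lem:meet}
In the situation of Lemma~\ref{lem:graph}(1), two edge-disjoint cycles that meet at a regular vertex of $G'$ also meet in $G$.
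\end{lemma}

\begin{proof}
The vertex $o$ has valence $d\ge4$. Its block $B$ and the graph $B-o$ are unions of classes. Let $B_1\supset B_0$ be the corresponding subgraphs of $G$. Then $B_0$ is connected, since any two of its edges lie on a common cycle. The contraction $B_1/B_0$ satisfies the hypothesis of Lemma~\ref{lem:graph}(2), where the $C_i$ are the classes of the $d$ edges at $o$. At least one of the two common endpoints is not the image of $B_0$. It is a vertex of $G$ that lies on every $C_i$, and hence on both cycles.
\end{proof}

\subsection{Existence of many cycles}

\begin{proposition}\label{prop:many}
There is $\delta=\delta(\iota)>0$ with the following property. Let $X$ be a Mumford curve of type $\iota$ whose genus $g$ is large in terms of $\iota$. Assume that either
\begin{enumerate}
\item every cycle of $G$ is pure, or
\item $G=G_\fp$ as in Proposition~\ref{prop:compare}, where $\iota(E)\le\iota$, and some $\fp'$ of different residue characteristic has the same line.
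\end{enumerate}
Then $\nu(G)\ge\delta g$.
\end{proposition}

\begin{proof}
We may assume that $\nu(G)\le g/(48V)$. We first find a subgraph $G_0\subset G$ of genus at least $g/2$ all of whose cycles are pure. In case (1) take $G_0=G$.

In case (2) put $G'=G_{\fp'}$, so that $\nu(G')=\nu(G)$. Delete from $G$ the classes that meet a non-regular vertex in $G'$. By Lemma~\ref{lem:regular} there are at most $g/2$ of them, and each lowers the genus by at most one. Let $a$ be a cycle of the remaining graph $G_0$, and let $c$ be a cycle disjoint from $a$ in $G$. By Lemma~\ref{lem:meet} they are also disjoint in $G'$. By \eqref{eq:cross}, the order of $\theta(a,c)$ is a power of each of the two residue characteristics. So $\theta(a,c)=0$, and $a$ is pure.

There is an absolute constant $C$ such that a graph with $e\ge1$ edges and genus at least $e/8$ has a cycle of length at most $C\log(2e)$, see \cite{BS}. Let $\lambda$ be the least length of a cycle in $G_0$. Then $\lambda\le C\log(6g)$. So for large $g$, Lemma~\ref{lem:cut} deletes at most $g/8$ edges besides bridges.

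What remains of $G_0$ has genus at least $3g/8$, and its components have at most $32V^3\lambda$ edges. One of them has positive genus at least one eighth of its number of edges. Hence $\lambda\le C\log(64V^3\lambda)$, which bounds $\lambda$ in terms of $V$. Finally, at least $3g/(256V^3\lambda)$ of the components contain a cycle.
\end{proof}

\section{A bound of Castelnuovo--Severi type}\label{sect:CS}

We call a cycle $b$ \emph{$m$-tame} if $q(b,c)\in1+\fm$ implies $q(b,c)=1$, for every flow $c$ with $|c_e|\le2m$ for all $e$. By \eqref{eq:cross}, such a cycle is pure.

\begin{theorem}\label{thm:CS}
For every $m$ there is $N(m)$ with the following property. If $X/K$ is any Mumford curve and $p>m$, then $G$ contains fewer than $N(m)$ pairwise disjoint $m$-tame cycles of size at most $m$.
\end{theorem}

The classical inequality can be proved by comparing the values of one function on the sheets of another. We follow the same plan, but our functions are defined only on parts of $X$. Let $n$ be large in terms of $m$, and suppose that there are $n^2$ cycles as in the theorem. The rest of this section derives a contradiction.

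\subsection{The choice of a projection}
Let $\varepsilon>0$ be the least radius of a closed ball in the metric graph $G$ that meets $n$ of the cycles. Let $x_0$ be the centre of such a ball. Join $x_0$ by geodesics of length at most $\varepsilon$ to a set $\mathcal B$ of $n$ cycles.

The cycles at distance less than $\varepsilon/2$ from one geodesic all meet a ball of radius less than $\varepsilon$ about its midpoint. So there are fewer than $n$ of them. Hence one of our cycles, say $a$, has distance at least $\varepsilon/2$ from all $n$ geodesics. Prolong the geodesic to $b\in\mathcal B$ slightly along $b$, so that it ends at a point $x_b$ of type $3$. The union $\mathcal T$ of these paths has distance at least $\varepsilon/3$ from $a$, and each path has length at most $2\varepsilon$.

Apply Lemma~\ref{lem:function} to $a$ and the component of $G\setminus a$ containing $\mathcal T$. Restrict $y$ to the preimage of a closed disc $D$ of radius very close to $1$. We obtain a finite morphism of affinoids
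\[
y:\mathcal X\longrightarrow D
\]
of degree at most $m$, and $\mathcal T$ and all $b\in\mathcal B$ lie in the interior of $\mathcal X$. The degree is at least $2$, since $\mathcal X$ contains cycles.

By lifting paths, we see that the connected set $y(\mathcal T)$ has distance at least $\varepsilon/4$ from the boundary point of $D$. So it lies in an open disc $D_1$ whose boundary point is joined to that of $D$ by a segment $I$ of length at least $\varepsilon/5$.

Let $Z$ be the normalization of $\mathcal X\times_D\mathcal X$ with the diagonal component removed. The projections $\pi_1,\pi_2:Z\to\mathcal X$ have degree less than $m$, and $\pi:Z\to D$ has degree less than $m^2$. A \emph{diagonal point} is a $K$-point of $Z$ at which $\pi_1=\pi_2$. There are finitely many, and they lie over the ramification points of $y$.

\subsection{Comparing a theta function on two sheets}
For $b\in\mathcal B$ consider the multivalued unit
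\[
w=(u_b\circ\pi_1)/(u_b\circ\pi_2)
\]
on $Z$. We call $z\in Z$ \emph{active for $b$} if $w$ maps $z$ to the open segment joining $0$ to $\infty$ in the Berkovich projective line. This does not depend on the branch. The active points form a closed subset of $\pi_1^{-1}(b)\cup\pi_2^{-1}(b)$. In particular, the boundary points of $Z$ are not active. On a component $\mathcal W$ of the set of inactive points, a branch of $w$ and all its continuations stay in a single disc $c(1+\fm)$.

Suppose that $\mathcal W$ contains a diagonal point. Take the branch of $w$ that uses the same germ of $u_b$ in the numerator and denominator at this point. Let $\gamma\subset\mathcal W$ be an embedded loop, or an embedded path between diagonal points. Then $\pi_1\gamma-\pi_2\gamma$ is closed, and its class $c\in H_1(G)$ satisfies $|c_e|\le2m$. Along $\gamma$ the value of $w$ is multiplied by $q(b,c)$. This constant lies in $1+\fm$, so it equals $1$ by tameness.

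We thus get a single-valued function $w_{\mathcal W}$ that equals $1$ at all diagonal points of $\mathcal W$. Define
\[
\varphi_b=v(w_{\mathcal W}-1)\quad\text{on each such }\mathcal W,\qquad \varphi_b=0\quad\text{elsewhere}.
\]
Then $\varphi_b:Z\to[0,\infty]$ is continuous. It vanishes at active points and is infinite at diagonal points. If $w_{\mathcal W}$ is identically $1$, then $\mathcal W$ is a connected component of $Z$. We ignore such components when speaking of slopes.

The function $\varphi_b$ is piecewise linear with integer slopes on a finite graph, which has rays going to the zeros of the functions $w_{\mathcal W}-1$. It is locally constant off this graph. By the slope formula, its gradient decomposes into finitely many paths along which $\varphi_b$ strictly increases. We call them \emph{flow lines}. An edge of slope $k$ carries exactly $k$ flow lines, and each flow line starts at an active point or at a boundary point.

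\begin{lemma}\label{lem:flux}
There is $M=M(m)$ such that for each $\rho\ge0$, at most $M(1+\rho/\varepsilon)$ flow lines meet the set $\{z\in\pi^{-1}(D_1):\varphi_b(z)\le\rho\}$.
\end{lemma}

\begin{proof}
We first count the flow lines that start at active points. Remove from the interior of $\mathcal X$ one point of type $3$ on each edge meeting $b$. There are at most $m$ such edges. Since $b$ is pure, $u_b$ has a single-valued branch $\tilde u$ on the complement. It jumps by a constant factor $j_e$ at the point removed from $e$.

Let $Z^\circ$ be the complement in $Z$ of the preimages of these points under $\pi_1$ and $\pi_2$. Put $\tilde w=(\tilde u\circ\pi_1)/(\tilde u\circ\pi_2)$ on $Z^\circ$. By following embedded paths from a diagonal point, we see that each $w_{\mathcal W}$ is locally of the form $\xi\tilde w$, with $\xi$ in the set
\[
\Sigma=\Big\{\prod_ej_e^{n_e}:|n_e|\le2m\Big\}.
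\]
If a flow line starts at an active point $z$, then the relevant $\xi\tilde w$ maps $z$ to the Gauss point. Thus $z$ has type $2$ and lies in $Z^\circ$. The number of flow lines starting at $z$ for this $\xi$ is at most the local degree of $\xi\tilde w$ at $z$.

For fixed $\xi$, the sum of these local degrees is at most the number of zeros of $\xi\tilde w-c$ on $Z^\circ$, where $c$ is a unit with sufficiently general reduction. We count these zeros with the slope formula. The boundary of $Z$ is inactive and contributes nothing. There are at most $4m^2$ other ends, and at each of them the slope has absolute value at most $2m$. So at most $8m^3(4m+1)^m$ flow lines start at active points.

Now suppose that $k$ flow lines start at the boundary and reach the given set. Truncate them when they reach it. The total increase of $\varphi_b$ along them is at most $k\rho$, and each of them passes over the whole segment $I$.

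Consider the edges $e$ over a general point of $I$. Let $\mu_e$ be the local degree of $\pi$ on $e$, and let $k_e$ be the number of truncated flow lines through $e$. Then $\sum\mu_e\le m^2$ and $\sum k_e\ge k$, and the slope on $e$ is at least $k_e$. By the Cauchy--Schwarz inequality,
\[
k\rho\ \ge\ \int_I\sum_e\frac{k_e^2}{\mu_e}\ \ge\ \frac{\varepsilon}{5}\cdot\frac{k^2}{m^2}.
\]
Hence $k\le5m^2\rho/\varepsilon$.
\end{proof}

Put $\Phi_b=\log(1+\varphi_b/\varepsilon)$. By the lemma, $\Phi_b$ has slope at most $M/\varepsilon$ over $D_1$. Every point over $y(\mathcal T)$ is joined to a point over $y(x_0)$ by a path over $y(\mathcal T)$ of length at most $2m\varepsilon$. Along such a path each $\Phi_b$ changes by at most $\kappa=2mM$.

The fibre over $y(x_0)$ has fewer than $m^2$ points. So there is a subset $\mathcal B'\subset\mathcal B$ of size at least $2^{-m^2}n$ such that $\{z\in\pi^{-1}(y(x_0)):\Phi_b(z)>\kappa\}$ is the same for all $b\in\mathcal B'$. For $b,b'\in\mathcal B'$ and $z$ over $y(\mathcal T)$, we obtain
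\begin{equation}\label{eq:transfer}
\Phi_b(z)>2\kappa\quad\Longrightarrow\quad\Phi_{b'}(z)>0\quad\Longrightarrow\quad z\text{ is not active for }b'.
\end{equation}

\subsection{Proof of Theorem \ref{thm:CS}}
Fix $b\in\mathcal B'$, and choose $\rho\notin v(K^\times)$ with $2\kappa<\log(1+\rho/\varepsilon)<3\kappa$. Every point with $\varphi_b=\rho$ lies on a flow line, and each flow line contains at most one such point. By Lemma~\ref{lem:flux} there are at most $M_1=Me^{3\kappa}$ such points over $D_1$.

Let $\Xi\subset D_1$ consist of their images, together with the branch points of the tree joining these images to the boundary of $D_1$. Then $|\Xi|\le2M_1$, and the components of $D_1\setminus\Xi$ are open discs and open annuli. The cycles are disjoint, so each point of $D$ lies in the image of at most $m$ of them. For large $n$ we can therefore choose $b'\in\mathcal B'$ whose image avoids $\Xi$ and the boundary point of $D_1$. Then $y(b')$ lies in a single component $A$ of $D_1\setminus\Xi$.

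The function $\varphi_b$ omits the value $\rho$ over $A$. So $\varphi_b>\rho$ on every component of $\pi^{-1}(A)$ that contains a diagonal point. These components generate an equivalence relation on the sheets of $y$ over $A$. It is invariant under monodromy, and the local monodromy at a branch point preserves each equivalence class. Passing to the quotient gives a factorization
\[
y^{-1}(A)\longrightarrow Y\longrightarrow A
\]
with $Y$ finite \'etale over $A$. Its degree is less than $p$, so its Galois closure has degree prime to $p$. By \cite[Section 6.3]{Be}, each component of $Y$ is a disc or an annulus. In particular, it is a tree.

Put $t=y(x_{b'})\in y(\mathcal T)\cap A$. This point has type $3$, and we choose one of its two tangent directions. For $x\in y^{-1}(t)$, let $\sigma(x)$ be the derivative of $v(u_{b'})$ at $x$ in that direction, measured in the metric of $D$. Then $\sigma(x)\ne0$ exactly when $x\in b'$. In that case its sign records the direction in which the image of the oriented cycle $b'$ crosses $t$.

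If $z\in\pi^{-1}(t)$ is not active for $b'$, then $\sigma(\pi_1z)=\sigma(\pi_2z)$. By \eqref{eq:transfer}, this applies to all the pairs that generate our equivalence relation. So $\sigma$ is constant on the preimage of the image $\bar x\in Y$ of $x_{b'}$.

Thus the image of $b'$ in $Y$ is a closed path that crosses $\bar x$ at least once, and always in the same direction. This is impossible in a tree. \qed

\section{Proofs of the main theorems}\label{sect:proofs}

\subsection{Large genus}
Given $\iota$, let $V$ and $\delta$ be as in Propositions~\ref{prop:valence} and~\ref{prop:many}, and put $m=\lceil30V/\delta\rceil$. Let $\mathcal F$ be a family of at least $\delta g$ edge-disjoint cycles in the graph of a curve of type $\iota$. Each vertex lies on at most $V/2$ of them, so their sizes add up to at most $3Vg$. Therefore
\begin{equation}\label{eq:markov}
\text{at most one tenth of the cycles in $\mathcal F$ have size greater than $m$.}
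\end{equation}
A cycle of size at most $m$ meets at most $m$ other members of $\mathcal F$.

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
Put $L=(4m+1)^{2m}$, $r=10L+m$, and $s(\iota)=\iota r$. The Galois group has at most $\iota$ orbits on the rank one summands of $T$. So there are embeddings $\fp_1,\dots,\fp_r$ with distinct residue characteristics and the same line.

Let $J(X)$ be isogenous to $E^g$ with $g$ large. By Proposition~\ref{prop:compare} and Lemma~\ref{lem:graph}, the graphs $G_i=G_{\fp_i}$ have the same cycles and the same non-zero edge functionals. Proposition~\ref{prop:many} gives a family $\mathcal F$ as above.

Let $b\in\mathcal F$ have size at most $m$ in both $G_1$ and $G_2$. We claim that $b$ fails to be $m$-tame for at most $L$ of the $\fp_i$. Consider the flows $c$ with $S(b,c)=0$ and $|c_e|\le2m$ for all $e$. Suppose that two of them, $c$ and $c'$, agree on the edges meeting $b$ in $G_1$ and in $G_2$. Then $c-c'$ is disjoint from $b$ in both graphs. By \eqref{eq:cross}, the order of $\theta(b,c-c')$ is a power of two different primes, so $\theta(b,c)=\theta(b,c')$.

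There are at most $2m$ such edges, so $\theta(b,c)$ takes at most $L$ values. If $b$ is not $m$-tame for $\fp_i$, then one of these values is non-zero and its order is a power of the residue characteristic of $\fp_i$. This proves the claim.

At least $10L$ of the $\fp_i$ have residue characteristic greater than $m$. For one of them, at most $|\mathcal F|/10$ of the cycles just considered fail to be $m$-tame. Apply \eqref{eq:markov} to $G_1$, $G_2$ and this $G_i$. We find at least $\frac35\delta g$ members of $\mathcal F$ that are $m$-tame and have size at most $m$ in $G_i$. Among them, at least $3\delta g/(5(m+1))$ are pairwise disjoint. Now Theorem~\ref{thm:CS} bounds $g$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:charp}]
We may take $E$ to be defined over $k=\Fb(j)$. Since $E$ is ordinary, the finite subgroup schemes of $E^g$ are defined over $\bar k$. Hence so is a curve $X$ with $J=J(X)$ isogenous to $E^g$. Embed $\bar k$ in the completed algebraic closure $K$ of $\Fb((1/j))$.

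The proof of Proposition~\ref{prop:compare} applies to the prime-to-$p$ Tate modules, with $\theta$ taking values in the prime-to-$p$ part of $\Q/\Z$. In the definition of $H$ we add the condition that $a$ be integral on the connected parts of the $p$-divisible groups. This condition does not depend on the embedding. At each embedding these connected parts are the $p$-divisible groups of the uniformizing tori, so $H$ is again the character group.

By Igusa \cite{Ig}, the Galois image and $-1$ generate $\prod_{l\ne p}\SL_2(\Z_l)$. So $X$ has type $2$. There is no root of unity other than $1$ in $1+\fm$, so every cycle is $m$-tame. Take $m$ as above for $\iota=2$, and put $p_1=m$. Proposition~\ref{prop:many}, \eqref{eq:markov} and Theorem~\ref{thm:CS} now bound $g$.
\end{proof}

\subsection{Fixed genus}
Let $E$ be a complex elliptic curve without CM, and let $J$ be a principally polarized abelian variety isogenous to $E^g$. Then $H_1(J,\Q)=\Q^g\otimes H_1(E,\Q)$. The polarization is the tensor product of a positive definite form and the intersection form.

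Fix a basis of $H_1(E,\Z)$ whose period $\tau_E$ lies in the standard fundamental domain of the upper half plane $\mathbb H$. Varying the complex structure on $H_1(E,\mathbb R)$ gives principally polarized abelian varieties $J_\tau$ for $\tau\in\mathbb H$. Each $J_\tau$ is isogenous to $E_\tau^g$, and $J_{\tau_E}=J$.

\begin{proposition}\label{prop:deform}
Let $\mathcal V\subset\mathcal A_g$ be a closed subvariety defined over $\Q$, and fix $\iota$ and $B$. Consider the curves $E/\Q$ with $\iota(E)\le\iota$ and $|j(E)|\le B$. For all but finitely many values of $j(E)$, the following holds. If $J\in\mathcal V(\C)$ is isogenous to $E^g$, then $J_\tau\in\mathcal V(\C)$ for all $\tau$.
\end{proposition}

\begin{proof}
Suppose there are counterexamples $(E_n,J_n)$ with distinct $j(E_n)$. The intersection of $\SL_2(\Z)$ with the Galois image of $E_n$ is a congruence subgroup of index at most $\iota$. After passing to a subsequence, we may assume that it is a fixed group $\Gamma$, and that the periods $\tau_n$ converge to some $\tau_\infty\in\mathbb H$.

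Let $Y_n\subset\Gamma\backslash\mathbb H\times\mathcal A_g$ be the image of $\tau\mapsto(\tau,(J_n)_\tau)$. Its points over $\tau_n$ are obtained by applying elements of $\Gamma$ to the lattice $H_1(J_n,\Z)$. They are Galois conjugates of $J_n$, so they lie in $\Gamma\backslash\mathbb H\times\mathcal V$.

The curve $Y_n$ is special. It is attached to a diagonal $\SL_2\subset\SL_2\times\operatorname{Sp}_{2g}$ whose real centralizer is compact. This group therefore lies in no proper parabolic subgroup, and $Y_n$ is strongly special in the sense of Clozel and Ullmo \cite{CU}. By their theorem we may pass to a subsequence with two properties. The $Y_n$ lie in an irreducible special subvariety $\mathcal Z$, and their canonical probability measures converge to that of $\mathcal Z$.

Let $z\in\mathcal Z$ lie over $\tau_\infty$. Then $z$ is a limit of points $z_n\in Y_n$. The lifts to the Siegel space of the maps $\tau\mapsto(J_n)_\tau$ are isometric embeddings up to a fixed scalar. So we can move $z_n$ along $Y_n$, by a distance tending to zero, until it lies over $\tau_n$. Then $z_n$ lies in $\mathcal Z'=\mathcal Z\cap(\Gamma\backslash\mathbb H\times\mathcal V)$.

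Since the $\tau_n$ are distinct, almost all $z_n$ lie on components of $\mathcal Z'$ that dominate $\Gamma\backslash\mathbb H$. So these components contain the whole fibre of $\mathcal Z$ over $\tau_\infty$, which has dimension $\dim\mathcal Z-1$. This forces $\mathcal Z'=\mathcal Z$. Hence $Y_n\subset\Gamma\backslash\mathbb H\times\mathcal V$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Jones \cite{Jo}, almost all $E/\Q$ have $\iota(E)=2$. For a prime $p\ge5$, the condition that $p\mid4A^3+27B^2$ and $p\nmid A$ has density $(p-1)/p^2$, and it makes $j(E)$ non-integral at $p$. These conditions are independent for finitely many primes, and the sum of their densities diverges. So almost all $E$ satisfy the hypotheses of Theorem~\ref{thm:uniform} with $\iota=2$. For them only the genera $g\le g_0(2)$ occur.

For each such $g$, apply Proposition~\ref{prop:deform} to the closure of the Jacobian locus. Each value of $j$ occurs with density zero, and the upper density of the curves with $|j|>B$ tends to zero as $B\to\infty$. So for almost all $E$, and for every $X$ with $J(X)$ isogenous to $E^g$, the whole family $J(X)_\tau$ lies in this closure.

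The Jacobian locus is open in its closure. Hence $J(X)_\tau$ is a Jacobian for all $\tau$ outside a discrete set, which proves the second assertion. Choose such a $\tau$ with $j(\tau)$ transcendental. By \cite{LZ} and \cite[Appendix B]{GS}, $E_\tau^g$ is not isogenous to a Jacobian if $g\ge12$. Thus $g\le11$.
\end{proof}

\end{document}
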